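# The topological central extensions of SL₁(D) over a p-adic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be a central division algebra of degree $n\ge2$ over a finite extension $F$ of $\mathbb Q_p$. We determine $H^2(\mathrm{SL}_1(D),\mathbb R/\mathbb Z)$, a problem left open by Prasad and Raghunathan in 1988. Except for the quaternion algebras over $\mathbb Q_2$ and $\mathbb Q_3$, it is isomorphic to the group of $p$-power roots of unity in $F$. We also compute it in those two cases. The proof transfers the question to Drinfeld's symmetric space, where it is controlled by the non-existence of invariant mod $p$ measures.

## 1. Introduction

Let $\mu(F)$ be the group of roots of unity of $F$, and let $m$ be the order of its $p$-primary part. Let $\mathbf G$ be an absolutely almost simple, simply connected $F$-group. The topological central extensions of $\mathbf G(F)$ are governed by $H^2(\mathbf G(F),\mathbb R/\mathbb Z)$.

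If $\mathbf G$ is isotropic, this group is isomorphic to $\mu(F)$. This is the work of Moore, Matsumoto, Deodhar, Deligne, Prasad–Raghunathan and Prasad–Rapinchuk; see [Mo, Ma, PR84, PRa].

If $\mathbf G$ is anisotropic, then $\mathbf G(F)=\mathrm{SL}_1(D)$ for a central division algebra $D$ of some degree $n\geq 2$. This group is profinite, and $H^2(\mathrm{SL}_1(D),\mathbb R/\mathbb Z)=H^2(\mathrm{SL}_1(D),\mathbb Q_p/\mathbb Z_p)$ by [PR, 2.0–2.1].

### Previous results

**Theorem PR** (Prasad–Raghunathan [PR]; see also [E, §1]). *Suppose $(F,n)\ne(\mathbb Q_2,2)$. Then $H^2(\mathrm{SL}_1(D),\mathbb R/\mathbb Z)$ is a cyclic $p$-group of order at least $m$. It is trivial if $m=1$ and $(F,n)\neq(\mathbb Q_3,2)$.*

The exact order remained open when $F$ contains a primitive $p$-th root of unity. The best upper bounds I know of are due to Ershov [E]. Write $p^N$ for the order, and $p^w$ for the $p$-part of the absolute ramification index of $F$. He proved:

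* $N\le w+6$ if $p\ge5$;
* $N\le w+1$ if $p\ge 4w+15$;
* $N\le w+1$ if $p\ge19$, $n$ is not a power of $p$, $F/\mathbb Q_p$ is Galois and $p^2\mid m$.

These bounds meet the lower bound only when $p\geq 17$ and $m=p^{w+1}$. In particular they give the order for cyclotomic $F$ when $p\geq19$ and $n$ is not a power of $p$.

### The new result

**Theorem A.** *For every prime $p$, every finite extension $F/\mathbb Q_p$ and every central division algebra $D$ of degree $n\ge2$ over $F$,*
$$
H^2(\mathrm{SL}_1(D),\mathbb R/\mathbb Z)\cong
\begin{cases}
\mathbb Z/2\oplus\mathbb Z/4&\text{if }(F,n)=(\mathbb Q_2,2),\\
\mathbb Z/3&\text{if }(F,n)=(\mathbb Q_3,2),\\
\mathbb Z/m&\text{otherwise.}
\end{cases}
$$

Thus the lower bound of Prasad and Raghunathan is sharp outside the two exceptional cases. This completes the computation of $H^2(\mathbf G(F),\mathbb R/\mathbb Z)$ for all absolutely almost simple, simply connected groups over $p$-adic fields. For $n\ge3$ we also construct a generator, from a second Chern class on the Fargues–Fontaine curve.

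The main new assertion is the third line. The two exceptional groups lie in height two Morava stabilizer groups, whose cohomology has been studied closely by topologists [H, BGH]. We treat them by a direct calculation in §8.

### Method

Taylor [T] shows that the second Drinfeld covering produces non-trivial line bundles on the first. A character of the Galois group gives an invariant class in $H^1(-,\mu_p)$. If the associated line bundle were trivial, Kummer theory would turn this class into an invariant mod $p$ measure on the space of rational hyperplanes. There is no such measure other than zero.

We use this idea one degree higher. The vanishing of invariant measures extends to $H^1$ with coefficients in measures (§3). On the Drinfeld tower, this bounds $H^2(\mathrm{SL}_1(D))$ by $H^2(\mathrm{SL}_n(F))$ when $D$ has invariant $\pm1/n$ (§4).

The Drinfeld tower does not see the other invariants. For these we apply the same vanishing to the Drinfeld upper half plane modulo translations. This gives a map from $H^2(\mathrm{SL}_1(D))$ to $H^2(\mathrm{SL}_1(D'))$, where $D'$ has smaller degree (§5). A Chern class computation and the cyclicity in Theorem PR show that this map is injective (§§6–7).

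Several ingredients have precedents. The duality of the Lubin–Tate and Drinfeld towers is used to compute continuous cohomology in [BSSW] and [Y]. The space $W$ of §5, with its description as a quotient of the half plane, appears in [B+], where its coherent cohomology is computed. The class of §6 is modelled on Deligne's construction [De] and on Zhao's metaplectic gerbes on $\mathrm{Bun}_G$ [Z].

## 2. Conventions and standard facts

Throughout, $\Lambda=\mathbb Z/p^k$. Group cohomology is continuous, and $\operatorname{Map}$ denotes continuous maps. Let $C$ be the completed algebraic closure of $F$. We fix compatible $p$-power roots of unity in $C$ and omit Tate twists.

### Cohomology

We work with small v-stacks over $*=\operatorname{Spd}C$ and their v-cohomology. For analytic adic spaces, v-cohomology with coefficients in $\Lambda$ is étale cohomology. It takes cofiltered limits of spatial diamonds to colimits [S, §§14–15]. In particular, for $U$ spatial and $T$ profinite,
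$$H^j(U\times T,\Lambda)=\operatorname{Map}(T,H^j(U,\Lambda)),\tag{2.1}$$
where $H^j(U,\Lambda)$ is discrete.

If a locally profinite group $H$ acts on a v-sheaf $Y$, the cover $Y\to[Y/H]$ gives a spectral sequence
$$E_1^{ij}=H^j(Y\times H^i,\Lambda)\ \Longrightarrow\ H^{i+j}([Y/H],\Lambda).\tag{2.2}$$
For $BH=[*/H]$, it gives $H^i(BH,\Lambda)=H^i(H,\Lambda)$.

### Vector bundles

For a perfectoid space $S$ over $C^\flat$, let $X_S$ be the Fargues–Fontaine curve for $F$. The untilt of $S$ over $C$ is a Cartier divisor $\infty\subset X_S$. We fix an isomorphism $\mathcal O(\infty)\cong\mathcal O(1)$ on $X_{C^\flat}$.

For $\lambda=r/n$ in lowest terms, $\mathcal O(\lambda)$ is the stable bundle of rank $n$ and degree $r$. Its endomorphism algebra $D_\lambda$ is a central division algebra of degree $n$ over $F$, and every such algebra occurs. The group $D_\lambda^\times$ acts on $\det\mathcal O(\lambda)\cong\mathcal O(r)$ by the reduced norm. Put $G_\lambda=\mathrm{SL}_1(D_\lambda)$. Up to isomorphism, $G_\lambda$ depends only on $\pm\lambda$ modulo $\mathbb Z$.

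We use the following facts from [FF] and [FS, II.2, III.4].

* **(B1)** Over a geometric point, every bundle is a direct sum of bundles $\mathcal O(\lambda)$. Tensor products of semistable bundles are semistable. If $\lambda>\mu$, then $\operatorname{Hom}(\mathcal O(\lambda),\mathcal O(\mu))=0$, over any $S$.
* **(B2)** Bundles on $X_S$ satisfy v-descent in $S$. Say that a bundle has *type $\lambda$* if it is isomorphic to $\mathcal O(\lambda)$ at each geometric point. The stack of bundles of type $\lambda$ is $BD_\lambda^\times$. The stack of fibrewise trivial bundles of rank $n$ is $B\mathrm{GL}_n(F)$.
* **(B3)** The functor $S\mapsto H^0(X_S,\mathcal O)$ is $\underline F$, and the v-sheafification of $S\mapsto H^1(X_S,\mathcal O)$ is zero.

### Groups

* **(G1)** For $n\geq2$, $H^2(\mathrm{SL}_n(F),\Lambda)=\operatorname{Hom}(\mu(F),\Lambda)$ [Mo, Ma].
* **(G2)** The abelianization of $\mathrm{SL}_1(D)$ is finite of order prime to $p$ [R]. Hence $H^2(G_\lambda,\Lambda)$ embeds in $H^2(G_\lambda,\mathbb Q_p/\mathbb Z_p)=\varinjlim_kH^2(G_\lambda,\mathbb Z/p^k)$.
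* **(G3)** A torsion-free $p$-adic analytic pro-$p$ group of dimension $d$ is a Poincaré group of dimension $d$. Its orientation character is given by the determinant of the adjoint representation [La, Se].

## 3. Measures and Drinfeld's space

For a second countable locally profinite space $Z$, let
$$M(Z)=\operatorname{Hom}(C_c^\infty(Z,\mathbb Z),\Lambda)$$
be the profinite group of $\Lambda$-valued measures on $Z$. For compact $Z$, let $M^0(Z)$ be the subgroup of measures of total mass zero.

Part (a) of the next lemma is the principle used in [T, §3]. Part (b) is the extension that we need.

**Lemma 3.1.** *Let $H$ be a second countable $p$-adic Lie group and $P$ a closed subgroup. Put $Z=H/P$ and $c=\dim_{\mathbb Q_p}Z$.*

*(a) If $c\ge1$, then $M(Z)^{K}=0$ for every open subgroup $K\subset H$.*

*(b) If $c\ge2$, then $H^1(H,M(Z))=0$.*

*Proof.* Let $d=\dim H$, and let $K$ be a torsion-free open pro-$p$ subgroup of $H$. We first show that
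$$H^i(K,M(Z))=0\qquad(i<c).\tag{3.1}$$
By dévissage we may take $\Lambda=\mathbb F_p$. The space $Z$ is a disjoint union of compact open orbits $K/P_z$, with $\dim P_z=d-c$. So $M(Z)=\prod_z M(K/P_z)$.

Apply Poincaré duality to the finite quotients of $M(K/P_z)$. Their cohomology groups are finite, so we may pass to the limit. With Shapiro's lemma this gives
$$H^i(K,M(K/P_z))\cong H^{d-i}(K,\operatorname{Map}(K/P_z,\mathbb F_p))^\vee\cong H^{d-i}(P_z,\mathbb F_p)^\vee .$$
The last group vanishes for $i<c$, by (G3) for $P_z$. This proves (3.1). Every open subgroup contains such a $K$, so (a) follows.

For (b), let $z\colon H\to M(Z)$ be a cocycle. By (3.1) we may subtract a coboundary and assume that $z|_K=0$. For $h\in H$ and $u\in K\cap hKh^{-1}$,
$$u\,z(h)=z(uh)=z(h\cdot h^{-1}uh)=z(h).$$
Hence $z(h)=0$ by (a). ∎

Let $F'\subset C$ be a finite extension of $\mathbb Q_p$, and let $d\geq1$. Let $\mathcal H$ be the profinite set of $F'$-rational hyperplanes in $\mathbb P^d$. Let $\Omega=\Omega^d_{F'}$ be their complement in $\mathbb P^d_C$. This is a connected rigid space over $C$. We quote two theorems.

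* **Junger** [J, Théorèmes A, B]. One has $\operatorname{Pic}\Omega=0$, and $\mathcal O(\Omega)^\times/C^\times$ is naturally the group of $\mathbb Z$-valued measures of mass zero on $\mathcal H$.
* **Colmez–Dospinescu–Nizioł** [CDN, Theorem 1.1]. The group $H^i(\Omega,\mathbb Z_p)$ vanishes for $i>d$. For $1\le i\le d$, it is equivariantly the $\mathbb Z_p$-dual of a generalized Steinberg representation $\mathrm{Sp}_i$. Here $\mathrm{Sp}_i$ is a quotient of $C^\infty(Z_i,\mathbb Z_p)$, for a partial flag manifold $Z_i$ of $\mathrm{GL}_{d+1}(F')$ of positive dimension.

In the first theorem, the unit attached to a measure $\mu$ is the limit of the Riemann products
$$\prod_{x\in\mathcal H_t}\bigl(\ell_x(z)/\ell_x(z_0)\bigr)^{\mu(x)}.\tag{3.2}$$
Here $\mathcal H_t$ is the set of hyperplanes modulo $\pi^t$, for a uniformizer $\pi$ of $F'$. The form $\ell_x$ is a unimodular lift of $x$, and $z_0\in\Omega(C)$ is a base point.

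**Lemma 3.2.** *(a) If $T$ is a disjoint union of profinite sets, then*
$$H^0(\Omega\times T,\Lambda)=\operatorname{Map}(T,\Lambda),\qquad H^1(\Omega\times T,\Lambda)=\operatorname{Map}(T,M^0(\mathcal H)).$$

*(b) The group $H^2(\Omega,\Lambda)$ has no non-zero $\mathrm{SL}_{d+1}(F')$-invariants. It vanishes if $d=1$.*

*Proof.* (a) We may assume that $T$ is profinite. The first formula follows from connectedness.

Write $\Omega$ as an increasing union of connected affinoids $U_s$ containing $z_0$. The system $H^0(U_s\times T,\Lambda)$ is constant. So (2.1) and the Milnor sequence give
$$H^1(\Omega\times T,\Lambda)=\operatorname{Map}\bigl(T,\varprojlim_s H^1(U_s,\Lambda)\bigr),$$
where the target has the inverse limit topology. By the Kummer sequence and Junger's theorem, there is an equivariant bijection
$$\kappa\colon M^0(\mathcal H)\longrightarrow H^1(\Omega,\Lambda)=\varprojlim_s H^1(U_s,\Lambda).$$
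Its source is compact and its target is Hausdorff. It therefore suffices to show that $\kappa$ is continuous.

A measure with zero image in $\Lambda[\mathcal H_t]$ lifts to an integral measure with zero image in $\mathbb Z[\mathcal H_t]$. The Riemann products (3.2) of the lift are products of ratios $\ell/\ell'$, normalized at $z_0$, with $\ell\equiv\ell'\bmod\pi^t$. On a fixed $U_s$, these ratios tend uniformly to $1$ as $t\to\infty$. For large $t$ the associated unit is thus a $p^k$-th power on $U_s$. This proves continuity.

(b) The groups $H^i(\Omega,\mathbb Z_p)$ are torsion-free, so $H^2(\Omega,\Lambda)=H^2(\Omega,\mathbb Z_p)/p^k$. This is zero if $d=1$. If $d\geq2$, it embeds in $\operatorname{Hom}(\mathrm{Sp}_2,\Lambda)\subset M(Z_2)$. Since $\mathrm{SL}_{d+1}(F')$ is transitive on $Z_2$, Lemma 3.1(a) applies. ∎

Consequently, for a closed subgroup $H\subset\mathrm{GL}_{d+1}(F')$, the spectral sequence (2.2) of $[\Omega/H]$ has
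$$E_2^{20}=H^2(H,\Lambda),\qquad E_2^{11}=H^1(H,M^0(\mathcal H)),\qquad E_2^{02}\subset H^2(\Omega,\Lambda)^H.\tag{3.3}$$

## 4. The invariant ±1/n

Put $\Omega=\Omega_F^{n-1}$. The next lemma is the fixed-determinant form of the Faltings–Fargues duality of towers; compare [SW, §7]. We recall the proof.

**Lemma 4.1.** *There is an isomorphism*
$$[\mathbb P^{n-1}_C/G_{1/n}]\cong[\Omega/\mathrm{SL}_n(F)],$$
*where $G_{1/n}$ acts through its linear action on the fibre of $\mathcal O(1/n)$ at $\infty$.*

*Proof.* Let $\mathcal Y$ be the stack of the following data:

* an injection $\mathcal F\to\mathcal E$ whose cokernel is a line bundle on $\infty$, where $\mathcal F$ is fibrewise trivial and $\mathcal E$ has type $1/n$;
* an isomorphism $\det\mathcal F\cong\mathcal O$.

Since $\det\mathcal E=(\det\mathcal F)(\infty)$, the second datum is equivalent to an isomorphism $\det\mathcal E\cong\mathcal O(1)$. By (B2), $\mathcal Y$ maps to $BG_{1/n}$ and to $B\mathrm{SL}_n(F)$. We identify the two fibres.

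Fix $\mathcal E=\mathcal O(1/n)$. The kernel $\mathcal F$ of a rank one quotient at $\infty$ has degree zero. A destabilizing subbundle of $\mathcal F$ would have slope at least $1/(n-1)>1/n$, which is impossible inside $\mathcal E$. So $\mathcal F$ is fibrewise trivial, and the first fibre is $\mathbb P^{n-1}_C$.

Fix $\mathcal F=\mathcal O^n$. Its enlargements $\mathcal E$ of length one at $\infty$ correspond to lines $\ell$ in the fibre at $\infty$. At a geometric point, such an $\mathcal E$ has degree one and non-negative slopes. Hence $\mathcal E\cong\mathcal O(1/a)\oplus\mathcal O^{n-a}$ for some $a$. We have $a<n$ exactly when a non-zero map $\mathcal O^n\to\mathcal O$ extends to $\mathcal E$. This happens exactly when $\ell$ lies in an $F$-rational hyperplane. So the second fibre is $\Omega$. ∎

**Proposition 4.2.** *If $(n-1)[F:\mathbb Q_p]\ge2$, then $|H^2(G_{1/n},\mathbb Q_p/\mathbb Z_p)|\le m$.*

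*Proof.* We compute $H^2(\mathcal Y,\Lambda)$ from both presentations.

On the projective side, $H^1(\mathbb P^{n-1}_C,\Lambda)=0$. The group $H^2(\mathbb P^{n-1}_C,\Lambda)=\Lambda$ is generated by the Chern class of the tautological line bundle. That bundle is equivariant, so its class comes from $\mathcal Y$. By (2.1) and (2.2), there is an exact sequence
$$0\to H^2(G_{1/n},\Lambda)\to H^2(\mathcal Y,\Lambda)\to\Lambda\to0.\tag{4.1}$$

On the Drinfeld side, use (3.3) with $H=\mathrm{SL}_n(F)$. By (G1), $|E_2^{20}|\le m$. By Lemma 3.2(b), $E_2^{02}=0$.

The homogeneous space $\mathcal H$ has dimension $(n-1)[F:\mathbb Q_p]\geq 2$. So $H^1(H,M(\mathcal H))=0$ by Lemma 3.1(b). The exact sequence
$$0\to M^0(\mathcal H)\to M(\mathcal H)\to\Lambda\to0$$
then shows that $E_2^{11}$ is a quotient of $\Lambda$.

Thus $|H^2(\mathcal Y,\Lambda)|\le m\,|\Lambda|$. By (4.1), $|H^2(G_{1/n},\mathbb Z/p^k)|\le m$ for every $k$. Now pass to the colimit over $k$. ∎

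## 5. Lowering the degree

Let $\lambda=r/n$ be in lowest terms, with $n\ge2$. Choose $0<n'<n$ with $rn'\equiv1\pmod n$, and put
$$r'=\frac{rn'-1}{n},\qquad n''=n-n',\qquad r''=r-r'.$$
Then $r''n'-r'n''=1$. The fractions $\lambda'=r'/n'$ and $\lambda''=r''/n''$ are the *Farey parents* of $\lambda$. They satisfy $\lambda'<\lambda<\lambda''$.

**Lemma 5.1.** *Over a geometric point, every non-split extension*
$$0\to\mathcal O(\lambda')\to\mathcal E\to\mathcal O(\lambda'')\to0$$
*has $\mathcal E\cong\mathcal O(\lambda)$.*

*Proof.* By (B1), $\mathcal E$ is a sum of stable bundles with slopes in $[\lambda',\lambda'']$. The vectors $v'=(n',r')$ and $v''=(n'',r'')$ form a basis of $\mathbb Z^2$. So the (rank, degree) vector of each summand is a non-negative integral combination of $v'$ and $v''$. These vectors add up to $v'+v''$. Hence $\mathcal E$ is isomorphic to $\mathcal O(\lambda)$ or to $\mathcal O(\lambda')\oplus\mathcal O(\lambda'')$.

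In the second case, the summand $\mathcal O(\lambda'')$ maps non-trivially to the quotient, because it has no non-zero map to $\mathcal O(\lambda')$. That map is an isomorphism, so the extension splits. ∎

Let $W(S)$ be the set of extensions of $\mathcal O(\lambda'')$ by $\mathcal O(\lambda')$ on $X_S$ that are non-split at every geometric point. Such extensions have no non-trivial automorphisms, so $W$ is a v-sheaf.

**Lemma 5.2.** *If $T$ is a disjoint union of profinite sets, then*
$$H^0(W\times T,\Lambda)=\operatorname{Map}(T,\Lambda),\qquad H^1(W\times T,\Lambda)=0.$$
*If $n'n''[F:\mathbb Q_p]\ge2$, then also $H^2(W,\Lambda)=0$.*

*Proof.* Put $h=n'n''$, and let $F'\subset C$ be the unramified extension of $F$ of degree $h$. The bundle $\mathcal Hom(\mathcal O(\lambda''),\mathcal O(\lambda'))$ is semistable of rank $h$ and degree $-1$. It is therefore $\mathcal O(-1/h)$, which is the pushforward of $\mathcal O(-1)$ from the Fargues–Fontaine curve for $F'$.

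On that curve, apply (B3) to the sequence $0\to\mathcal O(-1)\to\mathcal O\to\mathcal O_\infty\to0$. It identifies the sheaf of all extensions with $\mathbb A^1_C/F'$. Removing the zero section gives
$$W\cong(\mathbb A^1_C\smallsetminus F')/F'=\Omega^1_{F'}/F',$$
where $F'$ acts by translation. Restriction of measures gives a translation-equivariant isomorphism $M^0(\mathbb P^1(F'))\cong M(F')$.

Apply (2.2) to the action of $F'$ on $\Omega^1_{F'}\times T$, and use Lemma 3.2(a). The formula for $H^0$ follows. The term $E_2^{10}$ vanishes because $F'$ is divisible. The term $E_2^{01}$ vanishes because $M(F')^{F'}=0$, by Lemma 3.1(a). So $H^1(W\times T,\Lambda)=0$.

For $H^2(W,\Lambda)$ use (3.3). We have $E_2^{02}=0$ by Lemma 3.2(b). Since $[F':\mathbb Q_p]\ge2$, we have $E_2^{11}=0$ by Lemma 3.1(b).

It remains to show that $H^2(F',\Lambda)=0$. A topological central extension $\widetilde{F'}$ of $F'$ by $\Lambda$ is abelian, since its commutator pairing is bilinear on a divisible group. Multiplication by $p^k$ on $\widetilde{F'}$ then factors through a continuous homomorphism $s\colon F'\to\widetilde{F'}$. The map $x\mapsto s(p^{-k}x)$ is a splitting. ∎

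For a tuple $\boldsymbol\lambda=(\lambda_1,\dots,\lambda_s)$ of rational numbers $\lambda_i=r_i/n_i$, put
$$G_{\boldsymbol\lambda}=\Bigl\{(g_i)\in\prod_i D_{\lambda_i}^\times:\ \prod_i\operatorname{Nrd}(g_i)=1\Bigr\}.$$
For $s=1$ this is the group $G_{\lambda_1}$ already defined. By (B2), $BG_{\boldsymbol\lambda}$ classifies tuples of bundles $\mathcal E_i$ of type $\lambda_i$, together with an isomorphism $\bigotimes_i\det\mathcal E_i\cong\mathcal O(\sum_i r_i)$. Let $\mathcal E_{\boldsymbol\lambda}=\bigoplus_i\mathcal E_i$ be the universal direct sum.

Suppose that $\boldsymbol\nu$ is obtained from $\boldsymbol\lambda$ by replacing one non-integral entry $\lambda$ by its parents $\lambda',\lambda''$. Let $\mathcal Z$ classify an object of $BG_{\boldsymbol\nu}$ together with a nowhere split extension
$$0\to\mathcal E'\to\mathcal E\to\mathcal E''\to0,$$
where $\mathcal E'$ and $\mathcal E''$ are the two new entries. There are maps
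$$BG_{\boldsymbol\lambda}\xleftarrow{\ f\ }\mathcal Z\xrightarrow{\ g\ }BG_{\boldsymbol\nu}.\tag{5.1}$$
The map $g$ forgets the extension. The map $f$ replaces the pair $\mathcal E',\mathcal E''$ by $\mathcal E$. It is well defined by Lemma 5.1 and the identity $\det\mathcal E=\det\mathcal E'\otimes\det\mathcal E''$.

**Proposition 5.3.** *The map $g^*\colon H^2(G_{\boldsymbol\nu},\Lambda)\to H^2(\mathcal Z,\Lambda)$ is injective. It is bijective if $n'n''[F:\mathbb Q_p]\ge2$.*

*Proof.* The fibre of $g$ is $W$, so $\mathcal Z=[W/G_{\boldsymbol\nu}]$. By Lemma 5.2, row $0$ of (2.2) is the continuous cochain complex of $G_{\boldsymbol\nu}$, and row $1$ is zero. Hence the sequence
$$0\to H^2(G_{\boldsymbol\nu},\Lambda)\to H^2(\mathcal Z,\Lambda)\to H^2(W,\Lambda)$$
is exact. The last assertion of Lemma 5.2 finishes the proof. ∎

## 6. A class of order m

In this section assume that $m>1$. Take $\Lambda=\mathbb Z/m$, identified with $\mu_m$ over $F$. Local duality gives $H^2(F,\Lambda)=\Lambda$ and $H^j(F,\Lambda)=0$ for $j>2$. It also shows that the cup product on $H^1(F,\Lambda)=F^\times/F^{\times m}$ is perfect.

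Let $\mathbb F_q$ be the residue field of $F$. As a diamond,
$$X_S=(S\times_{\mathbb F_q}\operatorname{Spd}F)/\varphi_S^{\mathbb Z},$$
where $\varphi_S$ is the $q$-Frobenius [FS, II.1]. The same formula defines a v-stack $X_Y$ over $\operatorname{Spd}F$ for every v-stack $Y$ over $*$. The functor $Y\mapsto X_Y$ preserves fibre products, disjoint unions and v-covers.

The next lemma is a form of the known comparison between the cohomology of the curve and Galois cohomology; compare [Fa].

**Lemma 6.1.** *If $S$ is strictly totally disconnected, then naturally*
$$H^j(X_S,\Lambda)=\operatorname{Map}(\pi_0S,H^j(F,\Lambda)).$$

*Proof.* Pullback from $\operatorname{Spd}F$ gives a map from right to left. Both sides are the global sections of sheaves on the profinite set $\pi_0S$. By continuity of étale cohomology, passing to stalks reduces us to $S=\operatorname{Spa}(K,K^+)$ with $K$ algebraically closed. By dévissage we may use coefficients $\mathbb F_p$.

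Let $F_\infty$ be a completed Lubin–Tate tower of $F$. Its Galois group is $\mathcal O_F^\times$, and its tilt is $\mathbb F_q((t^{1/p^\infty}))$. The base change of $X_S$ to $F_\infty$ is $\mathbb D^*/\varphi_S^{\mathbb Z}$, where $\mathbb D^*$ is the perfectoid punctured open unit disc over $S$.

The space $\mathbb D^*$ is an increasing union of affinoid perfectoid annuli with dense restriction maps. So its structure sheaf has no higher cohomology. Its ring of functions is
$$B=\Bigl\{\sum_{i\in\mathbb Z[1/p]}a_it^i:\ a_i\in K,\ \ |a_i|\rho^i\to0\ \text{ for all }0<\rho<1\Bigr\},$$
where convergence is along the complements of finite sets. The map $\varphi_S$ raises each $a_i$ to its $q$-th power.

For every $a\in K$, the equation $b^q-b=a$ has a solution with $|b|\le|a|$. Hence $\varphi_S-1$ is surjective on $B$. Its kernel is $\mathbb F_q((t^{1/p^\infty}))$. So the map $\mathbb D^*/\varphi_S^{\mathbb Z}\to\operatorname{Spa}F_\infty^\flat$ is an isomorphism on $\mathcal O$-cohomology. By the Artin–Schreier sequence, it is an isomorphism on $\mathbb F_p$-cohomology.

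Both spaces are spatial. By (2.1), the same holds after taking the product with any power of $\mathcal O_F^\times$. Descent along $F_\infty/F$ proves the lemma. ∎

Thus the sheaf of complexes $S\mapsto R\Gamma(X_S,\Lambda)$ has constant cohomology sheaves $H^j(F,\Lambda)$. We obtain a spectral sequence, natural in $Y$:
$$E_2^{ij}=H^i(Y,H^j(F,\Lambda))\ \Longrightarrow\ H^{i+j}(X_Y,\Lambda).\tag{6.1}$$
Its top row is $j=2$. It therefore has a natural edge map
$$\textstyle\int\colon H^4(X_Y,\Lambda)\to H^2(Y,\Lambda).$$

A family $\mathcal E$ of rank $n$ bundles parametrized by $Y$ defines a $\mathrm{GL}_n$-torsor on $X_Y$. Pulling back the universal étale Chern classes on the algebraic stack $B\mathrm{GL}_{n,F}$ gives classes $c_i(\mathcal E)\in H^{2i}(X_Y,\Lambda)$. They satisfy $c_1(\mathcal E)=c_1(\det \mathcal E)$. They also satisfy the Whitney formula, because it holds on the classifying stacks of parabolic subgroups. Define
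$$\gamma_{\boldsymbol\lambda}=\textstyle\int c_2(\mathcal E_{\boldsymbol\lambda})\in H^2(G_{\boldsymbol\lambda},\mathbb Z/m).$$

In diagram (5.1), the bundle $f^*\mathcal E_{\boldsymbol\lambda}$ has a filtration with associated graded $g^*\mathcal E_{\boldsymbol\nu}$. The Whitney formula and the naturality of $\int$ give
$$f^*\gamma_{\boldsymbol\lambda}=g^*\gamma_{\boldsymbol\nu}.\tag{6.2}$$

**Proposition 6.2.** *If $\mathcal E_{\boldsymbol\lambda}$ has rank $n\ge3$, then $\gamma_{\boldsymbol\lambda}$ has order exactly $m$.*

*Proof.* Since $g^*$ is injective, (6.2) shows that the order of $\gamma_{\boldsymbol\nu}$ divides that of $\gamma_{\boldsymbol\lambda}$. Replacing entries by their parents repeatedly, we reduce to a tuple of integers $(d_1,\dots,d_n)$. Then $G_{\boldsymbol\lambda}$ is the diagonal torus of $\mathrm{SL}_n(F)$.

Choose $a,b\in F^\times$ such that the cup product $(a)(b)$ of their Kummer classes generates $H^2(F,\Lambda)$. Map $\mathbb Z^2$ to the torus by sending its basis to
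$$(a,a^{-1},1,1,\dots,1)\quad\text{and}\quad(b,1,b^{-1},1,\dots,1).$$
Put $Y=B\mathbb Z^2$. Then $X_Y$ is the quotient of $X_{C^\flat}$ by the trivial action of $\mathbb Z^2$. By Lemma 6.1,
$$H^*(X_Y,\Lambda)=\textstyle\bigwedge(e_1,e_2)\otimes H^*(F,\Lambda),$$
where $e_1,e_2$ is the standard basis of $H^1(\mathbb Z^2,\mathbb Z)$. For this $Y$ the map $\int$ is an isomorphism, because (6.1) is concentrated in $i,j\le2$.

The line bundle given by the character $1\mapsto a$ of the first factor $\mathbb Z$ has class $e_1\cup a$ in $H^1(X_Y,\mathbb G_m)$. Its Chern class is the Kummer boundary $x=\pm e_1(a)$. Likewise $b$ gives $y=\pm e_2(b)$.

The classes $c_1(\mathcal O(d_i))$ lie in $H^2(F,\Lambda)$. Their products with each other, with $x$ and with $y$ vanish, because $H^j(F,\Lambda)=0$ for $j>2$. So $c_2$ is the second elementary symmetric function of $x+y,\,-x,\,-y$. Since $x^2=y^2=0$,
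$$c_2=-xy=\pm e_1e_2\,(a)(b).$$
This class has order $m$. Hence the pullback of $\gamma_{\boldsymbol\lambda}$ to $Y$ has order $m$, and so does $\gamma_{\boldsymbol\lambda}$. ∎

## 7. Proof of Theorem A outside the exceptional cases

Write $H^2(G)=H^2(G,\mathbb Q_p/\mathbb Z_p)$. Let $\lambda=r/n$, and assume that $(F,n)$ is neither $(\mathbb Q_2,2)$ nor $(\mathbb Q_3,2)$. If $m=1$, the result is part of Theorem PR. So assume that $m>1$. By Theorem PR, it suffices to prove
$$|H^2(G_\lambda)|\le m.\tag{7.1}$$

Suppose that $n=2$. Our assumptions force $F\ne\mathbb Q_p$, so Proposition 4.2 gives (7.1).

For $n\ge3$ we use induction on $n$. If $r\equiv\pm1\pmod n$, then $G_\lambda\cong G_{1/n}$, and Proposition 4.2 applies. This includes the case $n=3$.

Otherwise both parents of $\lambda$ have denominator at least $2$. These denominators are coprime. So one parent, say $\lambda^*$, has denominator $n^*$ with $3\le n^*<n$.

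Consider (5.1) for $\boldsymbol\lambda=(\lambda)$ and $\boldsymbol\nu=(\lambda',\lambda'')$. By Proposition 5.3, $g^*$ is bijective on $H^2$ with every coefficient group $\mathbb Z/p^k$. Define
$$\Phi\colon H^2(G_\lambda,\mathbb Z/p^k)\xrightarrow{(g^*)^{-1}f^*}H^2(G_{\boldsymbol\nu},\mathbb Z/p^k)\xrightarrow{\ \mathrm{res}\ }H^2(G_{\lambda^*},\mathbb Z/p^k).$$
These maps are natural in the coefficients. They therefore induce a homomorphism $\Phi\colon H^2(G_\lambda)\to H^2(G_{\lambda^*})$.

The restriction of $\mathcal E_{\boldsymbol\nu}$ to $BG_{\lambda^*}$ is $\mathcal E_{\lambda^*}\oplus\mathcal V$, where both $\mathcal V$ and $\det\mathcal E_{\lambda^*}$ are pulled back from $X_{C^\flat}$. Hence
$$c_2(\mathcal E_{\lambda^*}\oplus\mathcal V)-c_2(\mathcal E_{\lambda^*})=c_1(\det\mathcal E_{\lambda^*})\,c_1(\mathcal V)+c_2(\mathcal V)$$
is pulled back from $H^4(X_{C^\flat},\mathbb Z/m)=0$. Together with (6.2), this gives
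$$\Phi(\gamma_\lambda)=\gamma_{\lambda^*}.$$

By Proposition 6.2 and (G2), the classes $\gamma_\lambda\in H^2(G_\lambda)$ and $\gamma_{\lambda^*}\in H^2(G_{\lambda^*})$ both have order $m>1$. Thus $\Phi$ is injective on a non-zero subgroup of $H^2(G_\lambda)$. By Theorem PR, $H^2(G_\lambda)$ is a cyclic $p$-group, so any two of its non-zero subgroups meet non-trivially. Hence $\Phi$ is injective. By induction,
$$|H^2(G_\lambda)|\le|H^2(G_{\lambda^*})|\le m .$$

This proves (7.1). It also shows that $\gamma_\lambda$ generates $H^2(G_\lambda)$ when $n\ge3$. ∎

## 8. The quaternion algebras over ℚ₃ and ℚ₂

Let $D$ be the quaternion division algebra over $\mathbb Q_p$, and let $\mathfrak P$ be the maximal ideal of its maximal order. Put $G=\mathrm{SL}_1(D)$ and $U_a=G\cap(1+\mathfrak P^a)$. The quotient $G/U_1$ has order $p+1$. For $a\geq1$, the group $\mathrm{gr}_a=U_a/U_{a+1}$ has order $p^2$ if $a$ is odd and order $p$ if $a$ is even [R]. Commutator subgroups below are closed.

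**Lemma 8.1.** *Suppose that $G=N\rtimes Q$, where $N$ is an open torsion-free pro-$p$ group. Suppose that a Sylow $p$-subgroup of $Q$ is cyclic or quaternion. Then $H^2(G,\mathbb Q_p/\mathbb Z_p)$ is Pontryagin dual to $H_1(Q,N^{\mathrm{ab}})$.*

*Proof.* By (G3), $N$ is an orientable Poincaré group of dimension $3$. So $H^2(N,\mathbb Q_p/\mathbb Z_p)$ is dual to $\operatorname{Hom}(N,\mathbb Z_p)$. This is zero because the Lie algebra of $N$ is perfect.

The hypothesis on $Q$ gives $H^2(Q,\mathbb Q_p/\mathbb Z_p)=0$. Since the extension splits, no non-zero Hochschild–Serre differential reaches the bottom row. Hence
$$H^2(G,\mathbb Q_p/\mathbb Z_p)=H^1(Q,\operatorname{Hom}(N^{\mathrm{ab}},\mathbb Q_p/\mathbb Z_p)),$$
which is dual to $H_1(Q,N^{\mathrm{ab}})$. ∎

### The case p = 3

Present $D$ by $i^2=-1$, $j^2=-3$ and $ij=-ji$. Writing elements as $1+bj^a$ identifies $\mathrm{gr}_a$ with $\mathbb F_9=\mathbb F_3[i]$ for odd $a$, and with $\mathbb F_3i$ for even $a$. The commutator map $\mathrm{gr}_a\times\mathrm{gr}_{a'}\to\mathrm{gr}_{a+a'}$ is
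$$(b,c)\longmapsto b\,c^{3^a}-c\,b^{3^{a'}}.\tag{8.1}$$

The elements $\omega=(-1+j)/2$ and $\omega'=(-1+ij)/2$ have order $3$. Put
$$\nu=\omega'\omega^{-1},\qquad N=\langle\nu\rangle U_2,\qquad Q=\langle i,\omega\rangle .$$
The image of $\nu$ in $\mathrm{gr}_1$ is $1-i$. The element $i$ generates $G/U_1$, inverts $\omega$, and acts by $-1$ on $\mathrm{gr}_a$ for odd $a$. So $N$ is normal of index $12$, and $|Q|=12$.

An element $g$ of order $3$ has $\operatorname{Nrd}(g-1)=3$. For $g\in N$, this norm is $0$ or $6$ modulo $9$. Hence $N$ is torsion-free, and $G=N\rtimes Q$.

By (8.1), for odd $a\ge3$ we have $[\nu,\mathrm{gr}_a]=\mathrm{gr}_{a+1}$ and $[\mathrm{gr}_2,\mathrm{gr}_a]=\mathrm{gr}_{a+2}$. Thus $[N,N]\supset U_4$. Since $N/U_2$ is cyclic, $[N,N]=[N,U_2]\subset U_3$. Its image in $\mathrm{gr}_3$ is the line $\mathbb F_3\,i(1-i)$.

So the images $A_2,A_3$ of $U_2,U_3$ in $A=N^{\mathrm{ab}}$ form a filtration $A\supset A_2\supset A_3\supset0$ with three quotients of order $3$. By (8.1), $\omega-1$ maps each of the first two quotients isomorphically onto the next. Therefore $\nu$ generates $A$ as a $\langle\omega\rangle$-module, and $A^{\omega}=A_3$.

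The relation $(\nu\omega)^3=1$ shows that $1+\omega+\omega^2$ kills $\nu$, and hence kills $A$. It follows that
$$H_1(\langle\omega\rangle,A)\cong\langle\omega\rangle\otimes A_3\cong\mathbb Z/3 .$$
The element $i$ acts by $-1$ on both tensor factors, so it acts trivially on this group. Thus $H_1(Q,A)=\mathbb Z/3$, and Lemma 8.1 gives the second line of Theorem A.

### The case p = 2

Now $D$ is Hamilton's algebra, with basis $1,i,j,k$. Let $Q$ be the group of $24$ Hurwitz units. It is generated by $i$ and $\omega=(-1+i+j+k)/2$.

For $a\ge3$, the exponential is a bijection from the trace zero part of $\mathfrak P^a$ onto $U_a$. So $N=U_3$ is torsion-free, and squaring is a bijection $U_a\to U_{a+2}$ for $a\geq3$. Since $[G:N]=24$, we have $G=N\rtimes Q$. Put $A=N^{\mathrm{ab}}$.

Identify the pure quaternions with $\mathbb Q_2^3$. The group $Q$ acts by cyclic permutations and by even numbers of sign changes. Consider the stable lattices
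$$L_0=\mathbb Z_2^3,\qquad L_1=\{(a,b,c)\in L_0: a+b+c\equiv0\},\qquad L_2=\{(a,b,c)\in L_0: a\equiv b\equiv c\},$$
with congruences modulo $2$. They have indices $1,2,4$ in $L_0$.

A stable lattice contained in $L_0$ but not in $2L_0$ contains $2L_0$: add a primitive vector to one of its sign changes, and permute. It is then one of $L_0,L_1,L_2$. Thus **every stable lattice is some $2^tL_s$, and is determined by its index.**

*Step 1: $|A|=128$.* Write $g\in N$ as $s+x$, with $s$ scalar and $x=x(g)$ pure. Then $s\in1+4\mathbb Z_2$. The norms $\operatorname{Nrd}(g-1)=2(1-s)$ and $\operatorname{Nrd}(x)=1-s^2$ have the same valuation. So $g\mapsto x(g)$ is an equivariant bijection $N\to2L_1$, and it takes $U_6$ onto $8L_0$.

On $U_6$ we have $x(gh)\equiv x(g)+x(h)\pmod{64L_0}$. Hence $N'=x^{-1}(8L_2)$ is a subgroup of index $4$ in $U_6$, and of index $128$ in $N$. The map $x$ induces a surjective homomorphism $N'\to8L_2/16L_2$. Its kernel consists of squares of elements of $N'$, because $x(g^2)=2s\,x(g)$.

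For $g,h\in N$ we have $ghg^{-1}h^{-1}=1+2\,(x(g)\times x(h))\,(hg)^{-1}$, where $\times$ is the cross product. Cross products of vectors in $L_1$ lie in $L_2$. Therefore
$$x(ghg^{-1}h^{-1})\equiv2\,x(g)\times x(h)\pmod{16L_0},\qquad 2\,x(g)\times x(h)\in8L_2 .$$
So $[N,N]\subset N'$.

Taking $x(g)=(2,-2,0)$ and $x(h)=(0,2,-2)$ gives the value $(8,8,8)\notin16L_0$. By the classification of stable lattices, $[N,N]$ maps onto $8L_2/16L_2$. The kernel of $N'\to8L_2/16L_2$ lies in the Frattini subgroup, so $[N,N]=N'$.

*Step 2: $A\cong L_1/4L_2$ as a $Q$-module.* Put $\alpha=i+j+k$ and $c(u)=\alpha u\alpha^{-1}u^{-1}$ for $u\in Q$. This is a crossed homomorphism, and it is trivial on $C_6=\langle-\omega\rangle$. One computes
$$c(i)=(-1-2j+2k)/3\in U_3\smallsetminus U_4 .$$
So $c$ takes values in $N$.

The element $\omega$ acts irreducibly on $\mathrm{gr}_3$. Also $jc(i)j^{-1}-c(i)=-4k/3$, so $c(i)^{-1}jc(i)j^{-1}$ generates $\mathrm{gr}_4$. Finally, $U_5$ consists of squares in $N$. Hence the $Q$-conjugates of $c(i)$ generate $N$ topologically.

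Let $I$ be the augmentation kernel of $\mathbb Z_2[Q/C_6]$. The rule $uC_6-C_6\mapsto c(u)$ defines a $Q$-map $I\to A$, which we have just shown to be surjective. The rule $uC_6\mapsto u\alpha u^{-1}$ identifies $I$ with $2L_1\cong L_1$. So $A$ is the quotient of $L_1$ by a stable lattice of index $128$. That lattice must be $4L_2$.

*Step 3: homology.* We have $H_1(Q,\mathbb Z_2)=H_2(Q,\mathbb Z_2)=0$. The sequence $0\to L_1\to\mathbb Z_2[Q/C_6]\to\mathbb Z_2\to0$ and Shapiro's lemma give
$$H_0(Q,L_1)=0,\qquad H_1(Q,L_1)=H_1(C_6,\mathbb Z_2)=\mathbb Z/2 .$$
The lattice $L_2$ is spanned by the four conjugates of $\alpha$, subject only to the relation that their sum is zero. Hence $H_0(Q,L_2)=\mathbb Z/4$.

The inclusion $4L_2\to L_1$ is twice a $Q$-map, so it induces zero on $H_1$. We obtain an exact sequence
$$0\to\mathbb Z/2\to H_1(Q,A)\to\mathbb Z/4\to0 .$$
The composite $H_1(Q,L_1)\to H_1(Q,A)\to H_1(Q,L_1/2L_1)$ is injective, and its target is an $\mathbb F_2$-vector space. So the sequence splits.

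Thus $H_1(Q,A)\cong\mathbb Z/2\oplus\mathbb Z/4$. Lemma 8.1 gives the first line of Theorem A, and the proof is complete. ∎
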